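\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\error}{\mathsf{error}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The Parallel Complexity of Matrix and Operator Scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

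\begin{abstract}
The {\em matrix scaling} problem asks for row and column multipliers that bring the row and column sums of a non-negative matrix to within $\eps$ of given targets. Each iteration of the Sinkhorn-Knopp algorithm runs well in parallel, but the number of iterations is polynomial in $1/\eps$, and the methods that converge faster take polynomially many sequential steps. We ask how much parallel time the problem really needs.

We show that, up to polylogarithmic factors, scaling to error $n^{-d}$ takes the same parallel time as evaluating a Boolean circuit of depth $d$. In one direction, we give a deterministic algorithm with polynomially many processors whose time is $\log(1/\eps)$ times a polylogarithm, however ill-conditioned the matrix is. In the other, we show that making a $0/1$ matrix doubly stochastic to error $n^{-O(d)}$ can evaluate any circuit of depth $d$. So the problem is in NC at quasi-polynomially small error and is P-hard at exponentially small error. We also give a deterministic algorithm for {\em operator scaling} that runs in polylogarithmic time on quasi-polynomially many processors. It rests on a random matrix estimate that needs only polylogarithmically many random bits.
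\end{abstract}

\section{Introduction}
An instance of matrix scaling consists of an $n\times m$ matrix $A$ with non-negative integer entries below $2^b$, and positive integer vectors $\br,\bc$ with a common sum $h$. A {\em scaling} of $A$ is a matrix $P=RAS$ with $R,S$ positive and diagonal. Its $\ell_1$-error is
\[
\error(P):=\|P\bone-\br\|_1+\|P^\top\bone-\bc\|_1 .
\]
We call $A$ {\em $(\br,\bc)$-scalable} if the error can be made arbitrarily small. The task is then to find $R,S$ with error at most a given $\eps$. A square matrix is $(\bone,\bone)$-scalable exactly when its support contains a perfect matching~\cite{LSW}.

The Sinkhorn-Knopp algorithm~\cite{SK} normalizes the rows and the columns in turn. Chakrabarty and Khanna~\cite{CK} showed that $O((h/\eps)^2(b+\log nh))$ iterations suffice; see also~\cite{AWR}. As they point out for matchings, this gives polylogarithmic parallel time when the relative error $\eps/h$ is inverse polylogarithmic. The algorithm cannot go much further, since its dependence on $1/\eps$ is polynomial in the worst case~\cite{KK,He}.

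In this paper we allow any algorithm with polynomially many processors. Parallel time and processors mean the depth and size of a uniform Boolean circuit. We write $\Lambda:=n+m+b+\log_2(h+1/\eps)$ for the size of an instance.

\begin{theorem}\label{thm:1}
The following hold.
\begin{enumerate}
\item Given an $(\br,\bc)$-scalable matrix and $0<\eps\le h$, a scaling with error at most $\eps$ can be computed deterministically in $\big\lceil \frac{\log(4h/\eps)}{\log(n+m)}\big\rceil$ phases. Each phase takes time $\polylog(\Lambda)$ on $\poly(\Lambda)$ processors.
\item Given a monotone circuit with $s$ gates in $d$ layers and fixed inputs, one can construct in logarithmic space a $(\bone,\bone)$-scalable $0/1$ matrix of order $\poly(s)$ and a number $\eps=s^{-O(d)}$ with the following property. In every scaling with error at most $\eps$, the value of each gate is obtained by comparing the ratio of two entries of $R$ with a fixed threshold.
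\end{enumerate}
\end{theorem}
\noindent
The monotone circuit value problem is P-complete~\cite{Gol}. Padding the matrix in part 2 with an identity block therefore gives a dichotomy.
\begin{corollary}\label{cor:1}
For all constants $c,\alpha>0$, the $(\bone,\bone)$-scaling of $n\times n$ matrices with $0/1$ entries
\begin{enumerate}
\item is in NC for error $2^{-\log^c n}$;
\item is P-hard for error $2^{-n^\alpha}$.
\end{enumerate}
\end{corollary}

\begin{remark}
The two parts of Theorem~\ref{thm:1} match. A phase gains a polynomial factor in accuracy, and a polynomial factor in accuracy simulates a layer of gates. An algorithm with time $(\log(1/\eps))^{0.99}\polylog(\Lambda)$ would evaluate every circuit of size $s$ and depth $d$ in time $d^{0.99}\polylog(s)$.
\end{remark}
\begin{remark}
Part 1 uses the recent NC algorithm for weighted bipartite matching~\cite{CGGRT}. For inverse polynomial relative error, it is a short step from that algorithm and the known connection to network flows~\cite{RZ}. The work lies in keeping the flow problems of polynomial size as $\eps$ shrinks. The polynomials are large, and we make no claim of practicality.
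\end{remark}

\paragraph{Application to the Permanent.}
Linial, Samorodnitsky and Wigderson~\cite{LSW} used scaling to approximate the permanent. Their method now runs in parallel.
\begin{corollary}
The permanent of a non-negative integer $n\times n$ matrix can be approximated within a factor $e^n$ in deterministic NC.
\end{corollary}
\begin{proof}
Test for a perfect matching using~\cite{CGGRT}. If there is one, compute $P=RAS$ with error $\eps=1/(4n)$. The entries of $P$ in any rows $I$ and columns $J$ sum to at least $|I|+|J|-n-\eps$. By max-flow min-cut, $P/(1-\eps)$ dominates a doubly stochastic matrix, and such a matrix has permanent at least $n!/n^n\ge e^{1-n}$~\cite{Ego}. So $(1-\eps)^ne^{1-n}\le\per P\le(1+\eps)^n$. Finally, $\per A=\per P/(\det R\det S)$.
\end{proof}

\paragraph{Extension to Operator Scaling.}
Gurvits~\cite{Gur} introduced the following non-commutative version of the problem. Given $n\times n$ matrices $A_1,\dots,A_m$, put $\Phi(Y):=\sum_iA_iYA_i^*$ and $\Phi^*(X):=\sum_iA_i^*XA_i$. A pair of positive definite Hermitian matrices $X,Y$ is an {\em $\eps$-scaling} if
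\begin{equation}\label{eq:op}
(1-\eps)X^{-1}\preceq\Phi(Y)\preceq(1+\eps)X^{-1},\qquad (1-\eps)Y^{-1}\preceq\Phi^*(X)\preceq(1+\eps)Y^{-1}.
\end{equation}
Equivalently, the matrices $B_i=X^{1/2}A_iY^{1/2}$ have $\sum B_iB_i^*$ and $\sum B_i^*B_i$ within $\eps$ of the identity. The tuple is {\em scalable} if it has an $\eps$-scaling for every $\eps>0$. Forster transforms and Brascamp-Lieb constants are among the problems that reduce to this one~\cite{BL}. No flow formulation is known, and our algorithm is entirely different.

\begin{theorem}\label{thm:op}
Given a scalable tuple with $b$-bit integer entries and $\eps\in(0,1/2)$, an $\eps$-scaling can be computed deterministically in time $\polylog(nmb/\eps)$ on $2^{O(\log^4(nm/\eps))}\poly(b)$ processors.
\end{theorem}
\noindent
So operator scaling to inverse polynomial error is in quasi-NC, and can be done in deterministic polylogarithmic space. This falls short of NC, which we leave open.

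\subsection{Perspective}
Matrix scaling with logarithmic dependence on $\eps$ is well understood sequentially. There are strongly polynomial algorithms~\cite{LSW,DR}, second-order methods~\cite{ALOW,CMTV}, and an almost-linear time algorithm~\cite{Chen}. The iteration bounds for all of these are polynomial in the dimension in the worst case.

Our algorithm combines a unary flow problem with a Newton step. Discretizing a convex flow at successively finer scales goes back to Hochbaum and Shanthikumar~\cite{HS}, and was applied to matrix scaling by Rote and Zachariasen~\cite{RZ}. Contracting arcs of large flow is an idea of Orlin~\cite{Orlin}.

For targets written in binary, P-hardness can be deduced from that of maximum flow~\cite{GSS}, and we borrow from that proof the geometrically decreasing priorities. With unit targets this route is closed, because feasibility is bipartite matching. Our hardness comes from precision alone.

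Operator scaling takes polynomial time~\cite{GGOW}, even with logarithmic dependence on $\eps$~\cite{AGLOW}. Scalability can be decided in NC~\cite{CGGRT}, but that test produces no scaling. We know of no earlier deterministic algorithm that finds one in sub-polynomial parallel time. Free probability suggests that a large random blow-up encodes the scaling; in particular, Mai and Speicher~\cite{MS} identify the limiting determinant with Gurvits' capacity. What we need is a finite version that survives with very little randomness. The proof follows the characteristics of the resolvent flow, as in~\cite{vSW}, and excludes outliers by a second moment, in the spirit of~\cite{HT}. Sums of bounded-independence increments appear in the generators of~\cite{Kane,CHHL}. Wang, Lau and Zhou~\cite{WLZ} use such increments to derandomize free matrix concentration sequentially, with the coefficient matrices known. Here the relevant coefficients are the unknown scaled matrices.

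\section{Network Flow Viewpoint of Matrix Scaling}\label{sec:flow}
Direct an arc $e=(i,j)$ from row $i$ to column $j$ whenever $A_{ij}>0$. This graph has $N:=n+m$ vertices and at most $N^2/4$ arcs. For a function $f$ on the arcs, let $\partial f(v)$ be the outflow at $v$ minus the inflow. For a vector $\rho$ on the vertices, let $\rho(W):=\sum_{v\in W}\rho_v$. Put $x_i=R_{ii}$, $x_j=1/S_{jj}$ and $\bt=(\br,-\bc)$. Then
\[
P_e=A_e\,x_i/x_j\qquad\text{and}\qquad\error(P)=\|\partial P-\bt\|_1 .
\]
We repeatedly look at the flow across a level set. Here is the simplest example.

\begin{lemma}\label{lem:level}
Any two scalings $P,P'$ of $A$ satisfy $|P'_e-P_e|\le\|\partial P'-\partial P\|_1$ on every arc.
\end{lemma}
\begin{proof}
Let $y=x'/x$ and $e=(i,j)$. By symmetry assume $y_i>y_j$, and let $W=\{v:y_v\ge y_i\}$. Arcs leaving $W$ have $P'\ge P$, and arcs entering it have $P'\le P$. So $0\le P'_e-P_e\le(\partial P'-\partial P)(W)$.
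\end{proof}

We use freely that rational arithmetic, powering with polynomially bounded exponents, connected components, shortest paths, matrix inversion and characteristic polynomials are in NC. We also need the following result.
\begin{theorem}[\cite{CGGRT}]\label{thm:match}
In a bipartite graph with polynomially bounded integer edge weights, a perfect matching of minimum weight can be found in NC, or its absence detected.
\end{theorem}

The next theorem describes one phase.
\begin{theorem}\label{thm:phase}
Let $A$ be $(\br,\bc)$-scalable and $\eps\le\delta\le4h$. From a scaling $P$ with error at most $\delta$, one can compute in NC a scaling with error at most $\delta/N$. Its multipliers have $O(N\Lambda)$ bits, whatever the bit length of the multipliers of $P$.
\end{theorem}
\begin{proof}
Set $Q:=40N^8$, $\mu:=\delta/Q$ and $\lambda:=1+Q^{-2}$. Call an arc {\em heavy} if $P_e>Q\delta$. The {\em clusters} are the connected components of the heavy arcs, ignoring directions. An arc is {\em crossing} if it joins two different clusters. We first balance the clusters by a flow problem, and then the vertices inside them by a linear system.

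\medskip\noindent{\em The flow problem.}
Contract the clusters. Replace each crossing arc $e$ by $2Q^2$ parallel copies of capacity one, where copy $s$ has cost
\[
w_{e,s}:=\lceil\log_\lambda(s\mu/P_e)\rceil .
\]
Find an integral flow of minimum cost in which each cluster $C$ has net outflow $a_C$ or $a_C+1$, where $a_C:=\lfloor\bt(C)/\mu\rfloor$.

Such a flow exists. Indeed, take a limit $F$ of scalings whose error tends to zero. Then $\partial F=\bt$, and Lemma~\ref{lem:level} gives $F_e\le(Q+1)\delta\le2Q^2\mu$ on crossing arcs. So $F/\mu$ is a fractional solution, and flow polytopes are integral. This also shows that $|a_C|$ is polynomially bounded. The costs are polynomially bounded because they are logarithms of the input numbers.

To apply Theorem~\ref{thm:match}, add a root. Join it to each $C$ by $|a_C|$ compulsory unit arcs, directed into $C$ if $a_C>0$ and out of $C$ otherwise, and by one optional arc into $C$. These arcs cost nothing, and we now seek a cheapest circulation. Make a left and a right vertex for every unit arc. Join left $a$ to right $a'$, at the cost of $a$, whenever $a'$ starts where $a$ ends. Join the two vertices of each non-compulsory arc at cost zero. The perfect matchings are exactly the circulations, decomposed into closed walks.

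By optimality the residual graph has no negative cycle. So there are integer potentials $\pi$, constant on clusters, such that for each crossing arc $e=(i,j)$,
\begin{equation}\label{eq:cs}
w_{e,s}\le\pi_i-\pi_j\ \text{ if copy $s$ is used},\qquad w_{e,s}\ge\pi_i-\pi_j\ \text{ if it is not}.
\end{equation}
Take the pointwise largest such $\pi$ for which all $x'_v:=x_v\lambda^{\pi_v}$ are at most $1$. This is a shortest path computation. Let $P'$ be the scaling given by $x'$; it agrees with $P$ inside clusters. Let $f_e$ be $\mu$ times the number of used copies of $e$.

\begin{lemma}\label{lem:prox}
Every crossing arc has $|P'_e-f_e|\le3\mu$ and $|P'_e-P_e|\le3\delta$.
\end{lemma}
\begin{proof}
By \eqref{eq:cs}, copy $s$ is unused if $s\mu>P'_e$ and used if $s\mu\le P'_e/\lambda$. Hence
\begin{equation}\label{eq:sand}
\min(2Q\delta,\ P'_e/\lambda-\mu)\le f_e\le P'_e .
\end{equation}
If $\pi_i=\pi_j$, then $f_e\le P'_e=P_e\le Q\delta$. Otherwise let $W=\{v:\pi_v\ge\max(\pi_i,\pi_j)\}$, a union of clusters. By \eqref{eq:sand}, arcs leaving $W$ have $f\ge P-\mu$ and arcs entering it have $f\le P$. Moreover
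\[
\sum_{\text{leaving}}(f-P)+\sum_{\text{entering}}(P-f)=(\partial f-\bt)(W)-(\partial P-\bt)(W)\le N\mu+\delta .
\]
Every term is at least $-\mu$, so every term is at most $\delta+N^2\mu\le2\delta$. In particular $|f_e-P_e|\le2\delta$.

In both cases $f_e\le(Q+2)\delta<2Q\delta$. So \eqref{eq:sand} gives $0\le P'_e-f_e\le(\lambda-1)f_e+\lambda\mu\le3\mu$, and both claims follow.
\end{proof}

\noindent{\em The linear system.}
By Lemma~\ref{lem:prox}, the residual $\rho:=\bt-\partial P'$ satisfies
\[
\|\rho\|_1\le2N^2\delta,\qquad\sum_C|\rho(C)|\le2N^2\mu .
\]
Obtain $\tilde\rho$ by subtracting $\rho(C)$ at one vertex of each cluster $C$. Solve the Laplacian system for the vector $y$ that vanishes at one vertex of each connected component and whose electrical flow $g_e:=P'_e(y_i-y_j)$ has $\partial g=\tilde\rho$.

\begin{lemma}\label{lem:newton}
We have $|g_e|\le4N^2\delta$ for all $e$, and $\|y\|_\infty\le4N^3/Q$.
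\end{lemma}
\begin{proof}
Work in one component and let $W=\{v:y_v>\theta\}$. All currents across the boundary of $W$ run outwards, and they sum to $\tilde\rho(W)$. So $|g_e|\le\|\tilde\rho\|_1\le4N^2\delta$, and heavy arcs have $|y_i-y_j|\le4N^2/Q$. If $W$ splits no cluster, then $\tilde\rho(W)=0$, and no arc crosses its boundary. Thus every $\theta$ strictly between the extreme values of $y$ splits a cluster. The range of $y$ is therefore covered by the intervals spanned by the fewer than $N$ arcs of a spanning forest of the heavy arcs.
\end{proof}

Let $x''_v:=x'_v(1+y_v)$. Then $P''_e=P'_e+g_e/(1+y_j)$, which is within $32N^5\delta/Q$ of $P'_e+g_e$. Since $\partial(P'+g)-\bt=\tilde\rho-\rho$, we get
\[
\error(P'')\le2N^2\mu+16N^7\delta/Q\le\delta/(2N).
\]
Round $x''$ to relative precision $\delta/(100Nh)$. The entries of $P''$ sum to at most $5h$, so the error stays below $\delta/N$.

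It remains to bound the magnitudes. By the maximality of $\pi$, every vertex is joined to some $v$ with $x'_v\in(1/\lambda,1]$ by a path of heavy arcs and arcs on which one of the inequalities \eqref{eq:cs} is tight. All these arcs have $\mu\le P'_e\le10Qh$. Each of them therefore changes $\log x'$ by $|\log(P'_e/A_e)|=O(\Lambda)$, and $|\log x''_v|=O(N\Lambda)$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:1}, Part 1}]
Multiply $A$ by a constant so that its entries sum to $h$. The error is then at most $4h$. Apply Theorem~\ref{thm:phase} with $\delta=4h,\,4h/N,\,4h/N^2,\dots$ until the bound is at most $\eps$.
\end{proof}

\section{New Lower Bound on the Parallel Time}
We now prove part 2. The circuit has $s\ge2$ AND and OR gates in layers $1,\dots,d$, with $d\le s$. A gate has one or two input wires with distinct sources. Each source is a gate of a lower layer or one of the constants $0,1$. For a large absolute constant $c$, set
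\[
B:=12s,\qquad\kappa:=\lceil c\log_2s\rceil,\qquad\omega_t:=2^{-\kappa t},\qquad\eps:=\omega_d/16 .
\]
The idea is that a long path carries a current that barely depends on the potentials at its ends. A node fed by two arcs and drained by such a path must settle near the larger of the two incoming potentials.

\paragraph{The network.}
There is a ground node $0$ and a node for each gate. An OR gate $g$ in layer $t$ owns the following arcs:
\begin{itemize}
\item for each input gate $u$, a {\em wire} $(u,g)$ of weight $\omega_t$;
\item for each input constant $v$, a wire $(0,g)$ of weight $\omega_t2^{Bv}$;
\item a {\em tail}, which is a path from $g$ to $0$ through new nodes, with $B$ arcs of weight $\omega_t$.
\end{itemize}
An AND gate owns the same arcs reversed, except that a constant $v$ gives weight $\omega_t2^{-Bv}$.

For the analysis only, define potentials $\rho_0=1$ and $\rho_g=2^{B\val(g)}$, interpolated geometrically along the tails. The {\em nominal current} of an arc $(u,v)$ is its weight times $\rho_u/\rho_v$. For a gate in layer $t$, the tail arcs have a common nominal current in $[\omega_t/2,2\omega_t]$. Its wires have nominal current at most $\omega_t$, with equality for at least one wire, which we call {\em tight}.

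\paragraph{The matrix.}
Let $k:=\kappa d+2B+2$, and let $H$ be the $k\times k$ matrix with $H_{ij}=1$ if $j\le i+1$ and $H_{ij}=0$ otherwise. Put
\[
p_i=2^{-i}\ (i<k),\qquad p_k=2^{-(k-1)},\qquad q_1=1,\qquad q_j=2^{j-2}\ (j\ge2).
\]
Summing geometric series shows that $(p_iH_{ij}q_j)$ is doubly stochastic. Its diagonal and superdiagonal entries are at least $1/4$, and they form a path through all $2k$ rows and columns.

The matrix $A$ has a diagonal block $H$ for each node. For each arc $(u,v)$ of weight $2^{-a}$, it has one further $1$, in row $i=a+B+1$ of block $u$ and column $j=B+3$ of block $v$. Since $-B\le a\le\kappa d+B$, these indices are in range and $p_iq_j=2^{-a}$. Distinct arcs get distinct entries. The diagonal of $A$ is all ones, so $A$ is scalable.

Let $P^\star$ be the scaling whose block $v$ has row multipliers $p_i\rho_v$ and column multipliers $q_j/\rho_v$. Its diagonal blocks are doubly stochastic, and its other entries are the nominal currents. Now fix any scaling $P$ with error at most $\eps$. Call the entry of $P$ belonging to an arc its {\em current}. Let $\sigma_v$ be the multiplier of the first row of block $v$ in $P$, divided by that in $P^\star$.

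\begin{lemma}\label{lem:cur}
The following hold.
\begin{enumerate}
\item The net current out of any set of nodes is at most $\eps$ in absolute value.
\item The current on an arc $(u,v)$ is within a factor $2$ of its nominal current times $\sigma_u/\sigma_v$.
\item Let a tail in layer $t$ run from $u$ to $v$. If $\sigma_u\ge\sigma_v$, each of its arcs has current at least $\omega_t/4-\eps$. If $\sigma_u\le\sigma_v$, each has current at most $4\omega_t+\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first claim, subtract the column sums of the corresponding blocks from their row sums.

There are at most $s(B+2)$ arcs, so $\error(P^\star)\le4s(B+2)\omega_1$. By Lemma~\ref{lem:level}, all entries of $P$ and $P^\star$ differ by at most $\eta:=5s(B+2)\omega_1$. For large $c$ we have $8k\eta\le1/4$. In the notation of Section~\ref{sec:flow}, $P_e/P^\star_e=y_i/y_j$ with $y=x/x^\star$. Along the spanning path of a block, each of these ratios lies in $[1-4\eta,1+4\eta]$. So on block $v$, the vector $y$ stays within a factor $(1-4\eta)^{-2k}\le\sqrt2$ of $\sigma_v$. This gives the second claim.

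Multiplying the second claim along a tail shows that the geometric mean of its currents is within a factor $4$ of $\omega_t(\sigma_u/\sigma_v)^{1/B}$. By the first claim, any two of these currents differ by at most $\eps$. The third claim follows.
\end{proof}

\begin{lemma}\label{lem:nogap}
When the values of $\sigma$ at the ground and the gates are sorted, consecutive values have ratio less than $64$.
\end{lemma}
\begin{proof}
Otherwise these nodes split into a high side and a low side, with a ratio of at least $64$ between the sides. Put the inner nodes of all tails on the side of the ground. Let $t$ be the lowest layer containing a gate on the other side. We bound the net current from high to low, gate by gate.

No arc of a gate below layer $t$ crosses the cut. The same holds for a gate of layer $t$ on the side of the ground.

For a gate of layer $t$ on the other side, all wires cross in one direction and the tail crosses once in the opposite direction. If the tail runs from high to low, Lemma~\ref{lem:cur} shows that the gate contributes at least $\omega_t/4-\eps-2\omega_t/32\ge\omega_t/8$. If the wires run from high to low, the tight wire carries at least $32\omega_t$ and the tail at most $5\omega_t$.

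For a gate above layer $t$, the arcs running from low to high carry at most $6\omega_{t+1}$ in total. The net current is thus at least $\omega_t/8-6s\,\omega_{t+1}>\omega_t/16\ge\eps$. This contradicts Lemma~\ref{lem:cur}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:1}, Part 2}]
By Lemma~\ref{lem:nogap}, every gate has $2^{-6s}<\sigma_g/\sigma_0<2^{6s}$. The multipliers of the first rows of blocks $g$ and $0$ have ratio $2^{12s\val(g)}\sigma_g/\sigma_0$. This exceeds $2^{6s}$ exactly when $\val(g)=1$. The matrix has order $O(s^3\log s)$ and is written down directly from the wiring, in logarithmic space.
\end{proof}

\section{Random Matrix Viewpoint of Operator Scaling}
We turn to Theorem~\ref{thm:op}; notation is local to this section. For a large absolute integer $C$, let
\[
p:=\lceil2n/\eps\rceil,\qquad\beta:=1+1/p,\qquad k:=(np)^C,\qquad\ell:=\beta k .
\]
Given $k\times\ell$ matrices $Z_1,\dots,Z_m$, the algorithm computes
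\begin{equation}\label{eq:alg}
M:=\sum_iA_i\otimes Z_i,\qquad\hat X:=\tr_k\big[(MM^*)^{-1}\big],\qquad\hat Y:=\big(I+\beta^{-1}\Phi^*(\hat X)\big)^{-1},
\end{equation}
where $\tr_k$ is the partial trace over the second factor, divided by $k$. We must choose the $Z_i$ from a small sample space. Set
\[
q:=\lceil2\log_2k\rceil,\qquad\theta:=\frac1{2q+2},\qquad\Gamma:=6n^2p,\qquad s_j:=(1-\theta/4)^j .
\]
Let $L=O(\log^2k)$ be the first index with $s_L\le\theta/(8\Gamma)$. Put $\tau_j:=\theta s_j/4$ for $j<L$ and $\tau_L:=s_L$, so that $\sum_j\tau_j=1$.

An {\em increment} is a tuple of $m$ random $k\times\ell$ matrices with entries $(g+\sqrt{-1}\,g')/\sqrt{2\ell}$. Here all the $g,g'$ are standard real Gaussians, and any $2q+2$ of them are independent.

\begin{theorem}\label{thm:rm}
Let the tuple be scalable, and let $Z^{(0)},\dots,Z^{(L)}$ be independent increments. With probability at least $3/4$, formula \eqref{eq:alg} gives an $\eps$-scaling for every $Z$ such that $\|Z_i-\sum_j\sqrt{\tau_j}Z_i^{(j)}\|\le1/(mk)$ for all $i$.
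\end{theorem}

We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ for the operator, Frobenius and trace norms. The symbol $\lesssim$ hides a fixed polynomial in $n,p,\log k$ that does not depend on $C$. For large $C$, this polynomial is at most $k^{0.01}$.

\subsection{A well-conditioned fixed point}
\begin{lemma}\label{lem:fix}
There are $X,Y\succ0$ with $X^{-1}=\Phi(Y)$ and $Y^{-1}=I+\beta^{-1}\Phi^*(X)$.
\end{lemma}
\begin{proof}
Scalability implies that $\Phi^*$ does not decrease the rank of a positive semidefinite matrix~\cite{Gur}. By compactness there is a $\nu>0$ such that, for every projection $\Pi$ of rank $a\ge1$, the $a$th largest eigenvalue of $\Phi^*(\Pi)$ is at least $\nu$. So if $X$ has eigenvalues $x_1\ge\dots\ge x_n>0$, then
\[
\beta\ln\det\big(I+\beta^{-1}\Phi^*(X)\big)-\ln\det X\ \ge\ \sum_a\big(\beta\ln(1+\nu x_a/\beta)-\ln x_a\big).
\]
As $\beta>1$, the right side tends to infinity when any $x_a$ tends to $0$ or $\infty$. The left side therefore has a minimizer. Its stationarity condition is the claimed pair of equations.
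\end{proof}

Let $B_i:=X^{1/2}A_iY^{1/2}$, and define $\Psi,\Psi^*$ from the $B_i$ in the same way as $\Phi,\Phi^*$. Then $\Psi(I)=I$ and $\Psi^*(I)=\beta(I-Y)$. The latter matrix has trace $n$ and eigenvalues at most $\beta$, so it is within $n/p$ of $I$. Thus $(X,Y)$ is an $(\eps/2)$-scaling. We will show that $\hat X$ is close to $X$.

We work with matrices of order $nk+n\ell\le3nk$, split into $2\times2$ blocks. Let $\cD$ consist of the matrices $\diag(U_1\otimes I_k,U_2\otimes I_\ell)$; we often omit the identity factors. Define $\cE(P):=\diag(\tr_kP_{11},\tr_\ell P_{22})\in\cD$. This map is positive, and $\|\cE(P)\|\le\|P\|_1/k$. Put
\[
J:=\diag(I,-I),\qquad V(Z):=\begin{pmatrix}0&\sum_iB_i\otimes Z_i\\ \sum_iB_i^*\otimes Z_i^*&0\end{pmatrix}.
\]
If $Z$ is an increment and $V=V(Z)$, a direct calculation gives
\[
\cS(P):=\E[VPV]=\diag\big(\Psi(\tr_\ell P_{22}),\ \beta^{-1}\Psi^*(\tr_kP_{11})\big).
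\]
The map $\cS$ is completely positive and $\cS(I)\preceq I$, so $\|\cS(P)\|\le\|\cE(P)\|$. Also $\cS(J)=\diag(-I,I-Y)$. Our goal is to invert
\begin{equation}\label{eq:H}
H:=J+\cS(J)+V(Z)=\diag(0,-Y)+V(Z).
\end{equation}
By the Schur complement formula, if $H$ is invertible then so is $MM^*$, and the first block of $\cE(H^{-1})$ is $X^{-1/2}\hat XX^{-1/2}$. So it suffices to prove that $\cE(H^{-1})$ is close to $J$.

The next lemma is the reason for the ratio $\beta$. It removes all dependence on the entries of the $A_i$.
\begin{lemma}\label{lem:gap}
There is a $U\in\cD$ with $U-\cS(U)=I$ and $I\preceq U\preceq\Gamma I$.
\end{lemma}
\begin{proof}
It suffices to show $\|U\|\le\Gamma$ for $U=\sum_{j\ge0}t^j\cS^j(I)$ with $0<t<1$, and then let $t\to1$. Let $u_a,v_b\ge1$ be the eigenvalues of the two blocks of $U$. In the corresponding eigenbases, put $w_{ab}=\sum_i|(B_i)_{ab}|^2$ and $w_{0b}=\beta Y_{bb}$. These are edge weights on a graph with row vertices $a$, column vertices $b$ and a ground $0$. Each row has weighted degree $1$ and each column has weighted degree $\beta$. The diagonal of the equation $U=I+t\cS(U)$ gives
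\[
\sum_bw_{ab}(u_a-v_b)\le1,\qquad\sum_aw_{ab}(v_b-u_a)+w_{0b}v_b\le\beta .
\]
Sort the values $u_a$, $v_b$ and the ground value $0$, and consider a gap of length $\gamma>0$. Suppose that $n_1$ rows and $n_2$ columns lie above it. Summing their inequalities shows that $\gamma$ times the weight of the cut is at most $3n$. Comparing degrees shows that the cut has weight at least $|n_1-\beta n_2|$. This is at least $1/p$, because $n_2\le n<p$ forces the integer $pn_1-(p+1)n_2$ to be non-zero. So each of the at most $2n$ gaps has length at most $3np$.
\end{proof}

\subsection{Adding the increments}
The following lemma, proved in Section~\ref{sec:step}, says that a small increment together with a deterministic correction barely changes $\cE$ of the inverse.
\begin{lemma}\label{lem:step}
Let $G$ be a fixed invertible Hermitian matrix with $\|G\|\lesssim1$, and let $0<\tau\le1$ satisfy $\tau\|\cE(G^2)\|\le\theta$. Let $V=V(Z)$ for an increment $Z$. With probability at least $1-k^{-0.1}$, the inverse $G':=(G^{-1}+\sqrt\tau\,V+\tau\cS(G))^{-1}$ exists and satisfies
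\[
\|G'\|_F\le2k^{0.6},\qquad\|\cE(G')-\cE(G)\|\le3k^{-0.8}.
\]
\end{lemma}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:rm}}]
Let $z:=s_L/(10\Gamma)$ and $\zeta:=k^{-0.7}$. Note that $1/z\lesssim1$. We run the recursion
\[
H_{j+1}:=H_j+\sqrt{\tau_j}\,V(Z^{(j)})+\tau_j\cS(G_j),\qquad G_j:=H_j^{-1},
\]
twice with the same increments. The first run starts at $H_0=J$. The second, marked by tildes, starts at $\tilde H_0=J+zU$; it is needed only to justify the last step of the first. We have $\|\tilde G_0-(J-zU)\|\le2z^2\Gamma^2\le z/4$.

Suppose that $j\le L$ and that the conclusion of Lemma~\ref{lem:step} has held at all earlier steps of both runs. For $i\le j$, we then have $\|\cE(G_i)-J\|\le\zeta$ and $\|\cE(\tilde G_i)-\tilde G_0\|\le\zeta$. The block diagonal part $D_j\in\cD$ of $H_j$ is therefore within $\zeta$ of
\[
J+(1-s_j)\cS(J)=\diag\big(s_jI,\ -s_jI-(1-s_j)Y\big).
\]
The difference $\Delta_j:=\tilde H_j-H_j$ lies in $\cD$ and is within $z/4+2\zeta\le z/2$ of $zU-(1-s_j)z\cS(U)=z(I+s_j\cS(U))$. Hence
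\begin{equation}\label{eq:delta}
(z/2)I\preceq\Delta_j\preceq(s_L/4)I .
\end{equation}
Since $J$ commutes with $\cD$ and anticommutes with every $V(Z)$, it follows that $JH_j+H_jJ\succeq s_jI$, and likewise for $\tilde H_j$. This gives $\|G_j\|\le2/s_j\lesssim1$ and $G_jJ+JG_j\succeq s_jG_j^2$. Applying $\cE$ and using $\|\cE(G_j)\|\le2$, we get $\|\cE(G_j^2)\|\le4/s_j$. The same bounds hold in the second run. So for $j<L$, Lemma~\ref{lem:step} applies to both runs, conditionally on the earlier increments.

The last step uses all the remaining variance and needs a better bound. Drop the subscript $L$ from $G,\tilde G,\Delta$. By \eqref{eq:delta} and $\|\tilde G\|\le2/s_L$, we have $\Delta\tilde G\Delta\preceq\Delta/2$. The resolvent identity now gives
\[
G-\tilde G=G(\Delta-\Delta\tilde G\Delta)G\succeq(z/4)G^2 .
\]
On the other hand, $\|\cE(G-\tilde G)\|\le\|J-\tilde G_0\|+2\zeta\le2z\Gamma$. So $\|\cE(G^2)\|\le8\Gamma\le\theta/\tau_L$, and Lemma~\ref{lem:step} applies once more to the first run.

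With probability at least $1-(2L+1)k^{-0.1}\ge3/4$, we thus have $\|G_{L+1}\|_F\le2k^{0.6}$ and $\|\cE(G_{L+1})-J\|\le\zeta$. Since $\|B_i\|\le1$, the matrix $H$ in \eqref{eq:H} satisfies $\|H-H_{L+1}\|\le\zeta+1/k\le2\zeta$. It is therefore invertible, with $\|H^{-1}\|_F\le4k^{0.6}$ and
\[
\|H^{-1}-G_{L+1}\|_1\le\|H^{-1}\|_F\cdot2\zeta\cdot\|G_{L+1}\|_F\le16k^{0.5}.
\]
So $\|\cE(H^{-1})-J\|\le\eta:=17k^{-1/2}$, which gives $(1-\eta)X\preceq\hat X\preceq(1+\eta)X$. The same relation then holds between $Y^{-1}$ and $\hat Y^{-1}$. Passing from $(X,Y)$ to $(\hat X,\hat Y)$ loses at most a factor $(1+\eta)/(1-\eta)$ in each inequality of \eqref{eq:op}. Hence $(\hat X,\hat Y)$ is an $\eps$-scaling.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:op}}]
Let $F$ be the Gaussian distribution function and let $r$ be a large multiple of $\lceil\log_2(mk)\rceil$. For each increment, evaluate a random polynomial of degree at most $2q+1$ over the field of order $2^r$ at $2mk\ell$ distinct points. This gives $(2q+2)$-wise independent uniform integers $w\in[0,2^r)$. With fully independent uniform $\xi\in(0,1)$, the variables $g=F^{-1}((w+\xi)/2^r)$ define an increment.

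The algorithm does not use the $\xi$. It replaces $g$ by an $O(r)$-bit approximation to $F^{-1}((w+1/2)/2^r)$, read from a table of polynomial size that is computed in NC from the Taylor series of $F$. It also rounds the weights $\sqrt{\tau_j/2\ell}$. The expected error in each entry of $Z$ is $2^{-\Omega(r)}$. By Markov's inequality, the distance condition of Theorem~\ref{thm:rm} holds with probability at least $3/4$.

So some choice of the polynomials succeeds, and they are described by $(L+1)(2q+2)r=O(\log^4(nm/\eps))$ bits. Try all choices in parallel. For each one, evaluate \eqref{eq:alg} exactly, and test \eqref{eq:op} using the signs of the coefficients of characteristic polynomials. Output the first pair that passes.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:step}}\label{sec:step}
We build an approximate inverse of degree $q$ in the Gaussians. Write $\sqrt\tau\,V=\sum_\alpha g_\alpha W_\alpha$, where the $g_\alpha$ are the real Gaussians of the increment and the $W_\alpha$ are fixed Hermitian matrices. Then $\sum_\alpha W_\alpha PW_\alpha=\tau\cS(P)$.

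For a word $\mathbf a=(\alpha_1,\dots,\alpha_a)$, let $T_{\mathbf a}:=W_{\alpha_1}G\cdots W_{\alpha_a}G$, with $T_\emptyset=I$. Let $h_{\mathbf a}$ be the Wick product of $g_{\alpha_1},\dots,g_{\alpha_a}$, that is, the corresponding product of monic Hermite polynomials. We use two standard facts~\cite{Janson}:
\begin{equation}\label{eq:wick}
g_\alpha h_{\mathbf a}=h_{\alpha\mathbf a}+\sum_{t:\,\alpha_t=\alpha}h_{\mathbf a\setminus t},\qquad
\E\Big\|\sum_{|\mathbf a|=a}h_{\mathbf a}K_{\mathbf a}\Big\|_F^2\le a!\sum_{|\mathbf a|=a}\|K_{\mathbf a}\|_F^2 .
\end{equation}
Here $\mathbf a\setminus t$ omits the $t$th letter and the $K_{\mathbf a}$ are any fixed matrices. We use the inequality only for $a\le q+1$, where $(2q+2)$-wise independence is enough. Define
\[
Q_a:=\sum_{|\mathbf a|=a}h_{\mathbf a}T_{\mathbf a},\qquad
R:=\sum_{a=0}^q(-1)^aGQ_a,\qquad
N_{c,d}:=\tau\sum_{|\mathbf c|=c,\ |\mathbf d|=d}h_{\mathbf{cd}}\,\cS(GT_{\mathbf c})\,GT_{\mathbf d}.
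\]
The identity in \eqref{eq:wick} gives $\sqrt\tau\,VGQ_a=Q_{a+1}+\sum_{c+d=a-1}N_{c,d}$. Also $\tau\cS(G)GQ_a=N_{0,a}$. The sums telescope, so $(G^{-1}+\sqrt\tau\,V+\tau\cS(G))R=I+\Xi$, where
\[
\Xi=(-1)^q(Q_{q+1}+N_{0,q})-\sum_{c\ge1,\ c+d<q}(-1)^{c+d}N_{c,d}.
\]

We need two estimates on the coefficients. Since $\tau\cS(G^2)\preceq\theta I$, induction on $a$ gives $\sum_{|\mathbf a|=a}T_{\mathbf a}T_{\mathbf a}^*\preceq\theta^aI$. Thus
\begin{equation}\label{eq:open}
\sum_{|\mathbf a|=a}\|T_{\mathbf a}\|_F^2\le3nk\,\theta^a .
\end{equation}
Next, each entry of the increment has variance $1/\ell$, and $\sum_i\|B_i\|_F^2=n$. By Cauchy-Schwarz, every matrix $P$ therefore satisfies
\[
\sum_\alpha|\Tr(W_\alpha P)|^2=\tau\,\E|\Tr(VP)|^2\le(n/\ell)\|P\|_F^2 .
\]
Each of the $2n^2$ entries of the two partial traces defining $\cE(P)$ has the form $\Tr(KP)$ with $\|K\|\le1/k$. Let $\langle P\rangle^2$ be the sum of their squared absolute values, so that $\|\cS(P)\|\le\|\cE(P)\|\le\langle P\rangle$. For $\mathbf c=\alpha\mathbf c'$ we have $\Tr(KGT_{\mathbf c})=\Tr(W_\alpha\,GT_{\mathbf c'}KG)$. Summing first over $\alpha$ and then using \eqref{eq:open}, we get for $c\ge1$
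\begin{equation}\label{eq:closed}
\sum_{|\mathbf c|=c}\langle GT_{\mathbf c}\rangle^2\le6n^4\|G\|^4\,\theta^{c-1}k^{-2}.
\end{equation}

Now combine \eqref{eq:wick}, \eqref{eq:open} and \eqref{eq:closed}, using $a!\,\theta^a\le2^{-a}$ for $a\le q+1$ and $2^{-q}\le k^{-2}$. We get $\E\|Q_a\|_F^2\le3nk\,2^{-a}$, and each term of $\Xi$ has expected squared Frobenius norm $\lesssim1/k$. For $a\ge1$ we also get $\E\langle GQ_a\rangle^2\lesssim k^{-2}$. There are only $O(q^2)$ terms, so
\[
\E\|R\|_F^2\lesssim k,\qquad\E\|\Xi\|_F^2\lesssim k^{-1},\qquad\E\langle R-G\rangle^2\lesssim k^{-2}.
\]
By Markov's inequality, with probability at least $1-k^{-0.1}$ we have $\|R\|_F\le k^{0.6}$, $\|\Xi\|_F\le k^{-0.4}$ and $\|\cE(R-G)\|\le k^{-0.9}$. Then $G'=R(I+\Xi)^{-1}$ exists and $\|G'\|_F\le2k^{0.6}$. Finally $G'-R=-G'\Xi$, so $\|\cE(G'-R)\|\le\|G'\|_F\|\Xi\|_F/k\le2k^{-0.8}$. \qed

\begin{thebibliography}{99}\small
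\bibitem{AGLOW} Z.~Allen-Zhu, A.~Garg, Y.~Li, R.~Oliveira, A.~Wigderson. Operator scaling via geodesically convex optimization, invariant theory and polynomial identity testing. STOC 2018.
\bibitem{ALOW} Z.~Allen-Zhu, Y.~Li, R.~Oliveira, A.~Wigderson. Much faster algorithms for matrix scaling. FOCS 2017.
\bibitem{AWR} J.~Altschuler, J.~Weed, P.~Rigollet. Near-linear time approximation algorithms for optimal transport via Sinkhorn iteration. NIPS 2017.
\bibitem{CK} D.~Chakrabarty, S.~Khanna. Better and simpler error analysis of the Sinkhorn-Knopp algorithm for matrix scaling. SOSA 2018.
\bibitem{CGGRT} A.~Chatterjee, S.~Ghosh, R.~Gurjar, R.~Raj, T.~Thierauf. Bipartite matching is in NC. ECCC TR26-100, revision 2, 2026.
\bibitem{CHHL} E.~Chattopadhyay, P.~Hatami, K.~Hosseini, S.~Lovett. Pseudorandom generators from polarizing random walks. Theory of Computing, 2019.
\bibitem{Chen} L.~Chen, R.~Kyng, Y.~P.~Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
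\bibitem{CMTV} M.~B.~Cohen, A.~M\k{a}dry, D.~Tsipras, A.~Vladu. Matrix scaling and balancing via box constrained Newton's method and interior point methods. FOCS 2017.
\bibitem{DR} D.~Dadush, A.~Ramachandran. Strongly polynomial frame scaling to high precision. SODA 2024.
\bibitem{Ego} G.~P.~Egorychev. The solution of van der Waerden's problem for permanents. Adv. Math., 1981.
\bibitem{BL} A.~Garg, L.~Gurvits, R.~Oliveira, A.~Wigderson. Algorithmic and optimization aspects of Brascamp-Lieb inequalities, via operator scaling. GAFA, 2018.
\bibitem{GGOW} A.~Garg, L.~Gurvits, R.~Oliveira, A.~Wigderson. Operator scaling: theory and applications. Found. Comput. Math., 2020.
\bibitem{Gol} L.~M.~Goldschlager. The monotone and planar circuit value problems are log space complete for P. SIGACT News, 1977.
\bibitem{GSS} L.~M.~Goldschlager, R.~A.~Shaw, J.~Staples. The maximum flow problem is log space complete for P. Theoret. Comput. Sci., 1982.
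\bibitem{Gur} L.~Gurvits. Classical complexity and quantum entanglement. JCSS, 2004.
\bibitem{HT} U.~Haagerup, S.~Thorbj{\o}rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group. Ann. of Math., 2005.
\bibitem{He} K.~He. Phase transition of the Sinkhorn-Knopp algorithm. arXiv:2507.09711.
\bibitem{HS} D.~S.~Hochbaum, J.~G.~Shanthikumar. Convex separable optimization is not much harder than linear optimization. JACM, 1990.
\bibitem{Janson} S.~Janson. {\em Gaussian Hilbert Spaces}. Cambridge University Press, 1997.
\bibitem{KK} B.~Kalantari, L.~Khachiyan. On the rate of convergence of deterministic and randomized RAS matrix scaling algorithms. Oper. Res. Lett., 1993.
\bibitem{Kane} D.~M.~Kane. A pseudorandom generator for polynomial threshold functions of Gaussian with subpolynomial seed length. CCC 2014.
\bibitem{LSW} N.~Linial, A.~Samorodnitsky, A.~Wigderson. A deterministic strongly polynomial algorithm for matrix scaling and approximate permanents. Combinatorica, 2000.
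\bibitem{MS} T.~Mai, R.~Speicher. Fuglede-Kadison determinants of matrix-valued semicircular elements and capacity estimates. arXiv:2406.15922.
\bibitem{Orlin} J.~B.~Orlin. A faster strongly polynomial minimum cost flow algorithm. Oper. Res., 1993.
\bibitem{RZ} G.~Rote, M.~Zachariasen. Matrix scaling by network flow. SODA 2007.
\bibitem{SK} R.~Sinkhorn, P.~Knopp. Concerning nonnegative matrices and doubly stochastic matrices. Pacific J. Math., 1967.
\bibitem{vSW} P.~von Soosten, S.~Warzel. Random characteristics for Wigner matrices. Electron. Commun. Probab., 2019.
\bibitem{WLZ} R.~Wang, L.~C.~Lau, H.~Zhou. Derandomizing matrix concentration inequalities from free probability. Preprint, 2026.
\end{thebibliography}
\end{document}
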